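\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sp}{\mathrm{Sp}}

\title[Zeros of eigenfunctions of quantum cat maps]{Quantum cat maps in any dimension: equidistribution of the zeros of all eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the zero divisors of the eigenfunctions of a quantized symplectic automorphism of a torus. We show that they equidistribute along every sequence of eigenfunctions if and only if no power of the automorphism preserves a nonzero rational isotropic subspace. No arithmetic symmetry is imposed on the eigenfunctions, and no value of Planck's constant is excluded.
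\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A\in\Sp_{2n}(\Z)$ act on the torus $\T:=\R^{2n}/\Z^{2n}$, endowed with its symplectic form $\omega$. We fix a linear complex structure compatible with $\omega$, which turns $\T$ into a principally polarized abelian variety. The quantization of $A$, or quantum cat map \cite{HB, BDB, Z}, acts on theta functions of level $N\geq1$, where $1/N$ plays the role of Planck's constant. An eigenfunction $\psi$ has a zero divisor $D_\psi\subset\T$ and a pointwise norm $|\B\psi|:\T\to\R_+$. We recall the definitions in Section \ref{sec2}. Since the work of Leb\oe uf and Voros \cite{LV}, one expects the zeros to spread uniformly when the dynamics is chaotic. In the language of currents, the problem is to decide whether
$$\frac1N[D_\psi]\longrightarrow\omega\qquad\text{as }N\to\infty.$$

For ergodic $A$, this holds outside a set of eigenfunctions of density zero, by quantum ergodicity \cite{BDB, Z} and an argument of Nonnenmacher--Voros \cite{NV} and Shiffman--Zelditch \cite{SZ}. In this paper we determine the matrices $A$ for which no eigenfunction has to be discarded.

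The usual way to the zeros goes through the weak limits of the probability measures proportional to $|\B\psi|^2\omega^n$, which are called semiclassical measures. If these have full support, then the zeros equidistribute. The difficulty is that in higher dimension a semiclassical measure can be carried by a finite union of proper subtori, and even of symplectic ones \cite{Kelmer, Kim}. Such a measure says nothing about the zeros away from its support. We will see that the zeros are much more rigid than the mass.

A subspace of $\R^{2n}$ is rational if it is spanned by integer vectors. We say that $A$ is \textbf{anisotropic} if no power $A^m$, $m\geq1$, preserves a nonzero rational subspace which is isotropic for $\omega$.

\begin{thm}\label{main}
Let $n\geq1$ and $A\in\Sp_{2n}(\Z)$. The following are equivalent.
\begin{enumerate}
\item The matrix $A$ is anisotropic.
\item For every sequence $(\psi_k)$ of eigenfunctions of $A$ with levels $N_k\to\infty$,
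$$\frac1{N_k}[D_{\psi_k}]\longrightarrow\omega$$
in the sense of currents.
\item For every nonempty open set $U\subset\T$ and every $\varepsilon>0$, all eigenfunctions $\psi$ of $A$ of sufficiently large level $N$ satisfy
$$\int_U|\B\psi|^2\,\omega^n\geq e^{-\varepsilon N}\int_\T|\B\psi|^2\,\omega^n.$$
\end{enumerate}
\end{thm}

The necessity of (1) comes from a construction of Kelmer \cite{Kelmer}. The new assertion is that there is no other obstruction. To our knowledge, (2) and (3) were previously available only when the characteristic polynomial of every power of $A$ is irreducible, as a consequence of \cite{Schwartz, DJ, Kim}.

For instance, the theorem applies to $M_1\oplus\dots\oplus M_n$ for hyperbolic matrices $M_i\in\mathrm{SL}_2(\Z)$ with distinct spectral radii, whose eigenfunctions need not be tensor products. For $M\oplus M$ the answer is arithmetic: all the zeros equidistribute exactly when $-1$ is not a norm from the quadratic field generated by the eigenvalues of $M$. Thus (2) holds for $M=\left(\begin{smallmatrix}2&3\\1&2\end{smallmatrix}\right)$ and fails for $M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. See Section \ref{examples}.

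A theta function of level $N$ can vanish to order $N$ at a point. Theorem \ref{main} excludes this behaviour for eigenfunctions.

\begin{cor}\label{order}
If $A$ is anisotropic, then the order of vanishing of an eigenfunction of level $N$ is $o(N)$, uniformly in the eigenfunction and in the point of $\T$.
\end{cor}

\subsection{Related results: Equidistribution of the mass}
When $n=1$ and $A$ is hyperbolic, Kurlberg and Rudnick \cite{KR} proved that the mass equidistributes for the eigenfunctions which are also eigenfunctions of a group of Hecke symmetries. Kelmer \cite{Kelmer} extended this theorem to higher dimensional matrices with distinct eigenvalues and without invariant rational isotropic subspace. He also showed that such a subspace produces eigenfunctions which concentrate on a coisotropic subtorus. Without Hecke symmetries, Kurlberg, Ostafe, Rudnick and Shparlinski \cite{KORS} obtained equidistribution of the mass for a set of levels of density one, under hypotheses on the characteristic polynomial.

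Some restriction of this kind is unavoidable. Already for $n=1$, Faure, Nonnenmacher and De Bi\`evre \cite{FND} found eigenfunctions which put half of their mass on a periodic orbit. Theorem \ref{main} shows that, for the zeros, Kelmer's condition on the powers of $A$ governs all eigenfunctions at all levels.

\subsection{Related results: Supports of semiclassical measures}
Dyatlov and Jin \cite{DyJin} used the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD} to show that semiclassical measures on compact hyperbolic surfaces have full support. Schwartz \cite{Schwartz} proved the same for cat maps with $n=1$. Dyatlov and J\'ez\'equel \cite{DJ} treated higher dimensional matrices with irreducible characteristic polynomial and a simple dominant eigenvalue.

The closest result to ours is due to Kim \cite{Kim}. Using Cohen's uncertainty principle \cite{Cohen}, she proves full support when all the powers of $A$ have irreducible characteristic polynomial. In the reducible case, she constructs semiclassical measures carried by two transversal symplectic subtori. The conclusion of these full support theorems is stronger than (3), since they replace $e^{-\varepsilon N}$ by a constant. Our proof does not use them, nor any fractal uncertainty principle.

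\subsection{Ingredients of the proof}
As in \cite{NV, SZ}, we consider a limit $u\leq0$ of the quasi-plurisubharmonic functions $\frac1{\pi N}\log|\B\psi|$. By compactness, it is enough to show that $u=0$ is the only limit. The map $A$ is not holomorphic, and there is no reason for $u$ to be invariant. What remains of the eigenfunction equation is a family of inequalities of Hopf--Lax type, one for each iterate of $A$. They imply that the closed set $Z:=\{u=0\}$ is invariant.

Suppose that a ball in the fastest stable space touches $Z$ from the outside at a point $z$. We rescale $u$ at the point $A^tz$, halfway along the orbit from $z$ to $A^{2t}z$, and we let $t$ tend to infinity. Looking backward along the orbit, we find that the tangent potential decays as fast as subharmonicity allows. Hopf's lemma then forces it to vanish on a line, as in the proof of Kashiwara's watermelon theorem \cite{Sj, Ho}. Looking forward, we obtain lines contained in $Z$.

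As in \cite{DJ, Kim}, lines in the fastest directions are dense in subtori, but here these subtori may be proper. We choose a maximal one, and we apply the previous step at points which are generic for a suitable invariant measure. This shows that $Z$ also contains the symplectic orthogonal of the subtorus, and anisotropy says that the two are complementary. Different rates of expansion are handled by an induction which starts from the slowest rational factor.

The argument is qualitative, and it leaves the following open.

\begin{quest}
Let $A$ be anisotropic. Can the factor $e^{-\varepsilon N}$ in Theorem \ref{main}.(3) be replaced by a negative power of $N$, or of $\log N$?
\end{quest}

\subsection{Organization of the paper}
In Section \ref{sec2} we define the limit potentials and we prove the propagation inequality. Section \ref{sec3} collects the linear algebra of anisotropic matrices. Tangent potentials are studied in Section \ref{sec4}, and we show in Section \ref{sec5} that the limit potentials vanish. Section \ref{sec6} contains the converse, the end of the proof of Theorem \ref{main}, and the examples.

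\section{States and limit potentials}\label{sec2}
We refer to \cite{Folland} for the metaplectic representation and the Wigner transform, and to \cite{GZ} for plurisubharmonic (psh) functions. We write $z=(q,p)\in\R^n\times\R^n$ and $\omega=\sum dq_i\wedge dp_i$. Functions and sets on $\T$ are identified with periodic functions and sets on $\R^{2n}$.

\subsection{Quantization}
Let $N\geq1$ and $h:=1/(2\pi N)$. The Weyl translations
$$T_{(q,p)}f(x):=e^{i(p\cdot x-p\cdot q/2)/h}f(x-q)$$
act on $L^2(\R^n)$, on Schwartz functions and on tempered distributions. Each $S\in\Sp_{2n}(\R)$ has a unitary metaplectic operator $\widehat S$, which acts on the same spaces. It is determined up to a scalar of modulus one by
$$\widehat S\,T_z\,\widehat S^{-1}=T_{Sz}.$$
A \textbf{state} of level $N$ is a nonzero tempered distribution $\psi$ which is an eigenvector of $T_\ell$, with eigenvalue of modulus one, for every $\ell\in\Z^{2n}$. An \textbf{eigenfunction} of $A$ is a state such that $\widehat A\psi\in\C\psi$. This definition includes all the choices of Bloch angles. An eigenfunction of $A$ is an eigenfunction of each of its powers.

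\subsection{Zero divisors}
A linear complex structure $J$ is compatible with $\omega$ if $\omega(z,Jw)$ is a scalar product. We denote its norm by $|\cdot|_J$. The standard structure $J_0(q,p)=(-p,q)$ gives the Euclidean norm. Choose $S\in\Sp_{2n}(\R)$ such that $J=S^{-1}J_0S$, and set
$$g(x):=(\pi h)^{-n/4}e^{-|x|^2/2h},\qquad g^J_z:=T_z\widehat S^{-1}g,\qquad \B^J\psi(z):=\int g^J_z\,\overline\psi.$$
Another choice of $S$ or $\widehat S$ multiplies $\B^J\psi$ by a constant of modulus one. For every $S\in\Sp_{2n}(\R)$, we have
\begin{equation}\label{cov}
|\B^J(\widehat S\psi)(Sz)|=|\B^{J'}\psi(z)|\quad\text{and}\quad|Sz|_J=|z|_{J'},\qquad\text{where }J':=S^{-1}JS.
\end{equation}

The Bargmann transform $e^{|z|_J^2/4h}\B^J\psi(z)$ is a nonzero $J$-holomorphic function. If $\psi$ is a state, then $|\B^J\psi|$ is periodic and the Bargmann transform is a theta function of level $N$. We denote its divisor on $\T$ by $D_\psi$. With $dd^c=\frac i\pi\partial\bar\partial$, the Poincar\'e--Lelong formula reads
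\begin{equation}\label{PL}
[D_\psi]=N\omega+dd^c\log|\B^J\psi|.
\end{equation}
We omit $J$ from the notation when only one complex structure is involved.

\subsection{Change of complex structure}
Given two compatible structures $J$ and $J'$, we consider the positive definite quadratic form
$$Q(v):=\min_{y\in\R^{2n}}\left(|v-y|_J^2+|y|_{J'}^2\right).$$

\begin{lem}\label{kernel}
There exists $C=C(J,J')$ such that every state $\psi$ satisfies
$$|\B^J\psi(z)|\leq Ch^{-n}\int_{\R^{2n}}e^{-Q(z-w)/2h}\,|\B^{J'}\psi(w)|\,dw.$$
In particular, the ratio of $\sup|\B^J\psi|$ and $\sup|\B^{J'}\psi|$ lies between two positive constants which depend only on $J$ and $J'$.
\end{lem}

\begin{proof}
The Wigner function of $g^J_z$ is $y\mapsto(\pi h)^{-n}e^{-|y-z|_J^2/h}$. Moyal's formula gives
$$|\langle g^J_z,g^{J'}_w\rangle|^2=\frac{(2\pi h)^n}{(\pi h)^{2n}}\int e^{-(|y-z|_J^2+|y-w|_{J'}^2)/h}\,dy=c(J,J')\,e^{-Q(z-w)/h}.$$
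It remains to pair $\overline\psi$ with the reproducing formula
$$g^J_z=(2\pi h)^{-n}\int\langle g^J_z,g^{J'}_w\rangle\,g^{J'}_w\,dw,$$
which converges in the Schwartz space.
\end{proof}

\subsection{Limit potentials}
The \textbf{upper limit} of a sequence of functions $(v_k)$ is
$$v(z):=\limsup_{k\to\infty,\ z'\to z}v_k(z').$$
We have $\limsup v_k(z_k)\leq v(z)$ whenever $z_k\to z$, and $v_k(z_k)\to v(z)$ along some subsequence for a suitable choice of $z_k\to z$. If the $v_k$ are psh and locally uniformly bounded above, then $v$ is psh or identically $-\infty$. Indeed, it is the decreasing limit of the upper semicontinuous regularizations of the functions $\sup_{k\geq K}v_k$.

A sequence of states $(\psi_k)$ is \textbf{normalized} if its levels $N_k$ tend to infinity and $\sup|\B^J\psi_k|$ stays between two positive constants. By Lemma \ref{kernel}, this does not depend on $J$. The \textbf{potential} $u^J$ of a normalized sequence is the upper limit of the functions
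$$u^J_k:=2h_k\log|\B^J\psi_k|=\frac1{\pi N_k}\log|\B^J\psi_k|.$$
It is periodic, $\max u^J=0$, and $u^J+\frac12|z|_J^2$ is psh.

\begin{lem}\label{change}
For every $z\in\R^{2n}$, there exist $y,w\in\R^{2n}$ such that
$$u^J(z)\leq u^{J'}(w)-|z-y|_J^2-|y-w|_{J'}^2.$$
\end{lem}

\begin{proof}
We can assume that $u^J(z)>-\infty$. Take a subsequence and $z_k\to z$ such that $u^J_k(z_k)\to u^J(z)$. In Lemma \ref{kernel}, we write $e^{-Q/2h}=e^{-Q/2}e^{-(1-h)Q/2h}$. The first factor is integrable, and we bound the rest of the integrand by its maximum. This gives points $w_k$ such that
$$u^J_k(z_k)\leq u^{J'}_k(w_k)-(1-h_k)Q(z_k-w_k)+o(1).$$
As $u_k^{J'}\leq o(1)$, the sequence $(w_k)$ is bounded. Any of its limit points $w$ satisfies $u^J(z)\leq u^{J'}(w)-Q(z-w)$, and the definition of $Q$ provides $y$.
\end{proof}

If $u^J(z)=0$, then the three terms on the right vanish, so that $w=z$ and $u^{J'}(z)=0$. Hence the nonempty closed set
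$$Z:=\{u^J=0\}\subset\T$$
does not depend on $J$. We call it the \textbf{microsupport} of $(\psi_k)$. It can only decrease when we pass to a subsequence. By \eqref{cov}, if $S\in\Sp_{2n}(\Z)$, then $(\widehat S\psi_k)$ is normalized and has microsupport $SZ$.

\begin{prop}\label{reduction}
Each of the assertions (2) and (3) of Theorem \ref{main} is equivalent to the following: every normalized sequence of eigenfunctions of $A$ has microsupport $\T$.
\end{prop}

\begin{proof}
Consider eigenfunctions with levels $N_k\to\infty$, scaled so that $\sup|\B\psi_k|=1$. The sequence $(u_k)$ is relatively compact in $L^1(\T)$ \cite[Chapter 8]{GZ}. It is therefore enough to compare the three assertions along sequences for which $(u_k)$ converges in $L^1(\T)$. By Hartogs' lemma, the limit is then the potential $u$.

By \eqref{PL}, the currents $N_k^{-1}[D_{\psi_k}]$ converge to $\omega+\pi\,dd^cu$. This is equal to $\omega$ if and only if $u$ is constant, that is, if and only if $Z=\T$.

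Set $I_k(U):=h_k\log\int_U|\B\psi_k|^2\omega^n\leq o(1)$. By Jensen's inequality, $\liminf I_k(U)$ is at least the mean of $u$ over $U$. On a ball of radius $r$ centered at a point of $Z$, this mean is at least $-r^2/2$. Hence $I_k(\T)\to0$. If $u=0$, then $I_k(U)\to0$ for every nonempty open set $U$. Otherwise $u$ is negative on the closure of some ball $U$, and $\limsup I_k(U)<0$.
\end{proof}

\subsection{The propagation inequality}
The next statement is the only property of eigenfunctions that we will need.

\begin{prop}\label{propagation}
Let $u$ be the potential of a normalized sequence of eigenfunctions of $A$, for any compatible complex structure. For every $z\in\R^{2n}$ and every $t\in\Z$, there exist $y,w\in\R^{2n}$ such that
\begin{equation}\label{star}
u(z)\leq u(w)-|z-y|^2-|A^ty-w|^2.
\end{equation}
\end{prop}

\begin{proof}
Fix $t$ and set $J':=A^{-t}JA^t$. If $\widehat A^t\psi_k=\mu_k\psi_k$, then \eqref{cov} gives
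$$|\B^{J'}\psi_k(z)|=|\mu_k|\,|\B^J\psi_k(A^tz)|.$$
By Lemma \ref{kernel}, $\log|\mu_k|$ is bounded. Thus $u^{J'}=u\circ A^t$. We apply Lemma \ref{change}, and we rename the point $A^tw$ as $w$.
\end{proof}

Taking $z\in Z$ in \eqref{star}, we see that $AZ=Z$.

\section{Anisotropic matrices}\label{sec3}
In Sections \ref{sec3} to \ref{sec5}, the matrix $A$ is anisotropic. Its powers are anisotropic too. Replacing $A$ by one of them, we assume that the multiplicative group generated by the numbers $\alpha/|\alpha|$, where $\alpha$ runs over the eigenvalues of $A$, is torsion-free.

The symbol $\perp$ always refers to $\omega$. The \textbf{rational hull} of a subset of $\R^{2n}$ is the smallest rational subspace which contains it. By Kronecker's theorem, the image in $\T$ of a linear subspace is dense in the image of its rational hull, which is a subtorus. Since $A$ permutes the rational subspaces, the rational hull of an invariant subspace is invariant.

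\subsection{The rational splitting}

\begin{lem}\label{semisimple}
Every invariant rational subspace $W$ satisfies $\R^{2n}=W\oplus W^\perp$. The matrix $A$ is diagonalizable over $\C$, and none of its eigenvalues is a root of unity.
\end{lem}

\begin{proof}
The subspace $W\cap W^\perp$ is rational, invariant and isotropic, so it is zero. Every invariant rational subspace thus has an invariant rational complement, and $A$ is semisimple. If an eigenvalue were a root of unity, then a power of $A$ would fix a rational line, and a line is isotropic.
\end{proof}

We have $\R^{2n}=\bigoplus\ker P(A)$, where $P$ runs over the irreducible factors over $\Q$ of the characteristic polynomial. This sum is $\omega$-orthogonal, because the only invariant complement of a summand is the sum of the others. Let $\lambda(P)$ be the largest modulus of a root of $P$. These roots are nonzero algebraic integers and are not roots of unity, so $\lambda(P)>1$. We denote by $\lambda_1>\dots>\lambda_s$ the values of $\lambda(P)$, and we set
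$$V_i:=\bigoplus_{\lambda(P)=\lambda_i}\ker P(A),\qquad V_{<i}:=V_1\oplus\dots\oplus V_{i-1}.$$

Let $E_{i,\rho}\subset V_i$ be the real invariant subspace attached to the eigenvalues of modulus $\rho$. The form $\omega$ puts $E_{i,\rho}$ in duality with $E_{i,1/\rho}$, and makes it orthogonal to all the other spaces $E_{j,\rho'}$. In particular, only moduli in $[\lambda_i^{-1},\lambda_i]$ occur in $V_i$. The fastest unstable and stable spaces of $V_i$ are
$$E_i^+:=E_{i,\lambda_i}\quad\text{and}\quad E_i^-:=E_{i,1/\lambda_i}.$$

\begin{lem}\label{hull}
Every invariant rational subspace $W\subset V_i$ is the rational hull of $W\cap E_i^-$.
\end{lem}

\begin{proof}
We first check that $W\neq0$ implies $W\cap E_i^-\neq0$. The spectrum of $A$ on $W$ is stable under Galois conjugation, so it contains a number of modulus $\lambda_i$. It is also stable under inversion, since $W$ is symplectic. This proves our claim.

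Now let $W'\subset W$ be the rational hull of $W\cap E_i^-$. The subspace $W\cap W'^\perp$ is rational and invariant, and its intersection with $E_i^-$ lies in $W'\cap W'^\perp=0$. By the claim, it is zero. Lemma \ref{semisimple} then gives $W=W'$.
\end{proof}

\subsection{The rotation part}
Let $R$ be the linear map which is equal to $\rho^{-1}A$ on each $E_{i,\rho}$. It is symplectic, it commutes with $A$, and it is diagonalizable with eigenvalues of modulus one. The closure $\K$ of the group generated by $R$ is a compact abelian Lie group. Its character group is isomorphic to the group generated by the eigenvalues of $R$, which is torsion-free. Hence $\K$ is a torus, possibly reduced to a point, and the powers of $R^2$ are dense in it.

\begin{lem}\label{rotation}
For every $v\in E_i^+$, there exists $\kappa\in\K$ such that the rational hull of $\kappa v$ is $A$-invariant and contains $v$.
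\end{lem}

\begin{proof}
Since $A=\lambda_iR$ on $E_i^+$, the span of $\K v$ is invariant, and so is its rational hull $W$. For each rational subspace $W'\subsetneq W$, the set $\{\kappa\in\K\mid\kappa v\in W'\}$ is a proper real analytic subset of the connected manifold $\K$. These countably many null sets do not cover $\K$, and for any $\kappa$ outside them the rational hull of $\kappa v$ is $W$.
\end{proof}

\subsection{An adapted complex structure}\label{adapted}
For $\rho>1$, choose a $\K$-invariant scalar product on $E_{i,\rho}$ and an orthonormal basis $(e_a)$. Let $(f_a)$ be the basis of $E_{i,1/\rho}$ such that $\omega(e_a,f_b)=\delta_{ab}$, and set $Je_a:=f_a$ and $Jf_a:=-e_a$. On the symplectic space $E_{i,1}$, we take for $J$ a compatible complex structure preserved by the compact group $\K$.

The resulting structure $J$ is compatible with $\omega$. It commutes with $\K$ and exchanges $E_i^-$ and $E_i^+$. For the associated norm, $\K$ acts by isometries and the spaces $E_{i,\rho}$ are mutually orthogonal. We use this complex structure and this norm until the end of Section \ref{sec5}.

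Let $\eta^\pm$ denote the orthogonal projection of a vector $\eta$ on $E_i^\pm$. As $t\to+\infty$, we have
\begin{equation}\label{asymptotic}
\lambda_i^{-t}A^{\pm t}\eta=R^{\pm t}\eta^\pm+o(|\eta|)\quad\text{modulo }V_{<i}.
\end{equation}

\section{Tangent potentials}\label{sec4}
We say that a function $u:\T\to[-\infty,0]$ is \textbf{admissible} if $u+\frac12|z|^2$ is psh, if $\max u=0$, and if $u$ satisfies the conclusion of Proposition \ref{propagation}. We fix such a function, and for $1\leq i\leq s+1$ we set
$$Z:=\{u=0\},\qquad Z_i:=Z+V_{<i}.$$
The set $Z_i$ is invariant. It is closed, because the image of $V_{<i}$ in $\T$ is compact. Adding $V_{<i}$ allows us to forget the directions which move faster than $\lambda_i$.

Let $1\leq i\leq s$. A unit vector $e\in E_i^-$ is an \textbf{exterior normal} to $Z_i$ at a point $z\in Z_i$ if, for some $r>0$,
\begin{equation}\label{ball}
z+\xi\notin Z_i\qquad\text{for all }\xi\in E_i^-\text{ with }|\xi-re|<r.
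\end{equation}
The aim of this section is to show that exterior normals create lines in $Z_i$.

\begin{prop}\label{lines}
Let $e$ be an exterior normal to $Z_i$ at $z$. If $(z^+,\kappa)\in\T\times\K$ is a limit point of $(A^{2t}z,R^{2t})$ as $t\to+\infty$, then
$$z^++\R\,\kappa Je\subset Z_i.$$
\end{prop}

\subsection{Rescaling}
Choose $t_j\to+\infty$ such that $(A^{2t_j}z,R^{2t_j})\to(z^+,\kappa)$. Translating $z$ by a vector of $V_{<i}$ does not affect \eqref{ball}. After extraction, it translates $z^+$ by a vector of $V_{<i}$, which does not affect the conclusion. We can thus assume that $z\in Z$.

Set $\epsilon_j:=\lambda_i^{-t_j}$. For $\zeta=a+\sqrt{-1}\,b\in\C$, we define
$$P_j(\zeta):=A^{t_j}z+\epsilon_jR^{t_j}(ae+bJe),\qquad\phi_j(\zeta):=\epsilon_j^{-2}\,u(P_j(\zeta))+a^2.$$
The map $P_j$ is complex affine. The function $\frac12\epsilon_j^{-2}|P_j(\zeta)|^2$ differs from $\frac12|\zeta|^2$ by an affine function, hence from $a^2$ by a harmonic function. Therefore $\phi_j$ is subharmonic. Moreover $\phi_j\leq a^2$, and $\phi_j(0)=0$ since $Z$ is invariant. The upper limit $\phi$ of $(\phi_j)$ is then a subharmonic function on $\C$, with
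$$\phi(\zeta)\leq a^2\quad\text{and}\quad\phi(0)=0.$$

\subsection{Backward and forward propagation}

\begin{lem}\label{twosides}
If $\phi(\zeta)>-\infty$, then there exist $\xi^-\in E_i^-$ and $\xi^+\in E_i^+$ such that $|\xi^\pm|^2\leq a^2-\phi(\zeta)$ and
$$z+ae+\xi^-\in Z_i,\qquad z^++b\,\kappa Je+\xi^+\in Z_i.$$
\end{lem}

\begin{proof}
Take a subsequence and $\zeta_j=a_j+\sqrt{-1}\,b_j\to\zeta$ such that $\phi_j(\zeta_j)\to\phi(\zeta)$. Fix a sign $\pm$, and apply \eqref{star} at the point $P_j(\zeta_j)$ with time $\pm t_j$. We obtain points $y_j=P_j(\zeta_j)+\epsilon_j\eta_j$ and $w_j$ such that
$$-u(w_j)+\epsilon_j^2|\eta_j|^2+|A^{\pm t_j}y_j-w_j|^2\leq\epsilon_j^2\left(a^2-\phi(\zeta)+o(1)\right).$$
The three terms on the left are nonnegative. The second one gives
$$\limsup|\eta_j|^2\leq a^2-\phi(\zeta).$$
The first one gives $u(w_j)\to0$. As $u$ is upper semicontinuous on the compact space $\T$, the distance from $w_j$ to $Z$ tends to zero. By the third term, the distance from $A^{\pm t_j}y_j$ to $Z$ also tends to zero.

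Since $e\in E_i^-$ and $Je\in E_i^+$, formula \eqref{asymptotic} shows that, modulo $V_{<i}$,
\begin{align*}
A^{-t_j}y_j&=z+a_je+R^{-t_j}\eta_j^-+o(1),\\
A^{t_j}y_j&=A^{2t_j}z+b_jR^{2t_j}Je+R^{t_j}\eta_j^++o(1).
\end{align*}
We use the line which corresponds to the chosen sign, and we take for $\xi^\pm$ a limit point of $R^{\pm t_j}\eta_j^\pm$. The lemma follows, because $Z_i$ is closed and stable under translation by $V_{<i}$.
\end{proof}

Suppose that $0\leq a\leq r$. The open ball of $E_i^-$ with center $ae$ and radius $a$ is contained in the ball which appears in \eqref{ball}. The vector $\xi^-$ must then satisfy $|\xi^-|\geq a$. We deduce that
\begin{equation}\label{strip}
\phi\leq0\quad\text{on the strip }\{0\leq a\leq r\}.
\end{equation}

\subsection{Hopf's lemma}
The following argument is classical in the study of analytic wave front sets \cite{Sj, Ho}.

\begin{lem}\label{hopf}
The function $\phi$ vanishes on the line $\{a=0\}$.
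\end{lem}

\begin{proof}
Suppose that $\phi$ is not identically zero on the open strip $\{0<a<r\}$. By \eqref{strip} and the maximum principle, it is negative there. It is then bounded above by a negative constant on the side $\{a=r/2\}$ of the rectangle $\{0\leq a\leq r/2,\ |b|\leq\pi/2\}$. The harmonic function $\sinh a\cos b$ vanishes on the three other sides. Hence there exists $c>0$ such that
$$\phi\leq-c\sinh a\cos b$$
on the rectangle. Using $\phi\leq a^2$ for $a<0$, we find that the mean of $\phi$ over the circle $|\zeta|=\delta$ is at most $-c\delta/\pi+O(\delta^2)$. For small $\delta$, this contradicts $\phi(0)=0$.

Thus $\phi=0$ on the open strip. Upper semicontinuity gives $\phi\geq0$ on $\{a=0\}$, and \eqref{strip} gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lines}]
We apply Lemma \ref{twosides} with $a=0$ and any $b\in\R$. By Lemma \ref{hopf} we have $\xi^+=0$, so that $z^++b\,\kappa Je\in Z_i$.
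\end{proof}

\section{Rigidity of admissible potentials}\label{sec5}

\subsection{Setup}
This section is devoted to the following statement, which no longer involves quantization.

\begin{prop}\label{rigidity}
The only admissible function is $u=0$.
\end{prop}

We have $Z_{s+1}=\T$ since $Z$ is not empty, and we want to show that $Z_1=\T$. We argue by descending induction. Fix $i$ such that $Z_{i+1}=\T$, and consider the projection
$$\varpi:\T\longrightarrow\T':=\R^{2n}/(V_i+\Z^{2n}).$$
The induction hypothesis says that $\varpi(Z_i)=\T'$, and we have to prove that $Z_i=\T$.

For an invariant rational subspace $W\subset V_i$, we set
$$C_W:=\{x\in\T\mid x+W\subset Z_i\}.$$
This set is compact, and it is preserved by $A$ and by the translations of $W$. We fix a subspace $W$ of maximal dimension among those which satisfy $\varpi(C_W)=\T'$. This is possible because the zero subspace has this property.

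\subsection{Generic points}
The Haar measure of $\T'$ lifts to a probability measure on $C_W$. We average this lift over the subtorus defined by $W$, and we take a limit point of the Ces\`aro means of its images by the powers of $A$. We obtain a probability measure $\nu$ on $C_W$ which is invariant under $A$ and under the translations of $W$, and whose projection on $\T'$ is the Haar measure.

We say that $x\in\T$ is \textbf{generic} if, for all $x'\in\T'$ and $\kappa\in\K$, there exists $y\in\varpi^{-1}(x')$ such that every point of $(y+W)\times\{\kappa\}$ is a limit point of $(A^{2t}x,R^{2t})$ as $t\to+\infty$.

\begin{lem}\label{generic}
Almost every point for $\nu$ is generic.
\end{lem}

\begin{proof}
The map $\Phi(x,\kappa):=(A^2x,R^2\kappa)$ preserves the product $m$ of $\nu$ and the Haar measure of $\K$. We establish two properties of almost every ergodic component of $m$.

First, it projects to the Haar measure of $\T'\times\K$. Indeed, $A^2$ is mixing on $\T'$ by Lemma \ref{semisimple}, and the rotation by $R^2$ is ergodic on $\K$. The map induced by $\Phi$ on $\T'\times\K$ is therefore ergodic.

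Second, it is invariant under the translations of $W$. This is Hopf's argument. For $\xi\in W\cap E_i^-$, the map $\tau(x,\kappa):=(x+\xi,\kappa)$ preserves $m$, and the forward orbits of a point and of its image by $\tau$ are asymptotic. The forward Birkhoff limits of continuous functions are thus $\tau$-invariant. They are dense among the $\Phi$-invariant functions of $L^2(m)$, so all of these are $\tau$-invariant. It follows that, for every continuous $f$, the functions $f$ and $f\circ\tau$ have the same conditional expectation on the $\Phi$-invariant sets. Hence almost every ergodic component is $\tau$-invariant. We let $\xi$ run over a countable dense subset of $W\cap E_i^-$, and we use Lemma \ref{hull}.

For $m$-almost every $(x,\kappa_0)$, the limit set of the forward orbit contains the support of an ergodic component with these two properties. This support is stable under $W$ and projects onto $\T'\times\K$. Multiplying the second coordinate by $\kappa_0^{-1}$, we conclude that $x$ is generic.
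\end{proof}

\subsection{Exterior normals at generic points}

\begin{lem}\label{normals}
Let $x$ be generic. If $e$ is an exterior normal to $Z_i$ at a point $z\in x+E_i^-$, then $Je\in W$.
\end{lem}

\begin{proof}
By Lemma \ref{rotation}, there exists $\kappa\in\K$ such that the rational hull $W'\subset V_i$ of $\kappa Je$ is invariant and contains $Je$. Let $x'\in\T'$, and take $y\in\varpi^{-1}(x')$ as in the definition of a generic point. The forward orbits of $x$ and $z$ are asymptotic, so Proposition \ref{lines} applies to every point of $(y+W)\times\{\kappa\}$. It gives
$$y+W+\R\,\kappa Je\subset Z_i.$$
Taking closures, we get $y\in C_{W+W'}$. As $x'$ is arbitrary, $\varpi(C_{W+W'})=\T'$. The maximality of $W$ implies that $W'\subset W$.
\end{proof}

The next step is an elementary case of Bony's invariance theorem \cite{Bony}.

\begin{lem}\label{orthogonal}
If $x\in Z_i$ is generic, then $x+(W^\perp\cap V_i)\subset Z_i$.
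\end{lem}

\begin{proof}
Set $F:=W^\perp\cap E_i^-$ and $Y:=\{\xi\in E_i^-\mid x+\xi\in Z_i\}$. The set $Y$ is closed and contains $0$. The distance $d:E_i^-\to\R_+$ to $Y$ is Lipschitz, hence differentiable almost everywhere.

Let $\xi$ be a point of differentiability. If $\xi\in Y$, then $d$ has a minimum at $\xi$ and its gradient is zero. Otherwise, let $\xi_0$ be a point of $Y$ nearest to $\xi$. The gradient is then $e:=(\xi-\xi_0)/|\xi-\xi_0|$, which is an exterior normal to $Z_i$ at $x+\xi_0$. By Lemma \ref{normals}, every $v\in F$ satisfies
$$\langle v,e\rangle=\omega(v,Je)=0.$$
The derivatives of $d$ along $F$ thus vanish almost everywhere, and $d$ is invariant under the translations of $F$. Hence $x+F\subset Z_i$. By Lemma \ref{hull}, the rational hull of $F$ is $W^\perp\cap V_i$, and we conclude since $Z_i$ is closed.
\end{proof}

\subsection{The potential is zero}

\begin{proof}[Proof of Proposition \ref{rigidity}]
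Let $\Sigma\subset Z_i$ be the support of $\nu$. By Lemmas \ref{generic} and \ref{orthogonal}, and because $Z_i$ is closed, we have $\Sigma+(W^\perp\cap V_i)\subset Z_i$. We also have $\Sigma+W=\Sigma$, and Lemma \ref{semisimple} gives
$$V_i=W\oplus(W^\perp\cap V_i).$$
Therefore $\Sigma+V_i\subset Z_i$. As $\varpi(\Sigma)=\T'$, this means that $Z_i=\T$. The induction is complete, and $Z=Z_1=\T$.
\end{proof}

\section{Equidistribution of the zeros}\label{sec6}

\subsection{Isotropic subspaces}
We now show that anisotropy is necessary. The eigenfunctions are those of Kelmer \cite{Kelmer}. We check that their localization is exponential, and that a subspace preserved by a power of $A$ is enough.

\begin{prop}\label{converse}
If $A$ is not anisotropic, then it has a normalized sequence of eigenfunctions whose microsupport is a proper subset of $\T$.
\end{prop}

\begin{proof}
Suppose that $A^m$ preserves a rational isotropic subspace $W$ of dimension $r\geq1$. The statement is unchanged by conjugation in $\Sp_{2n}(\Z)$. We can thus assume that $W$ is spanned by the directions of $p_1,\dots,p_r$, and we use the complex structure $J_0$.

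Let $N$ be even. The distributions fixed by all the $T_\ell$, $\ell\in\Z^{2n}$, are the sums
$$\chi=\sum_{\alpha\in\Z^n}c_\alpha\,\delta_{\alpha/N}$$
with $c_\alpha$ periodic modulo $N$. They form a finite dimensional space preserved by $\widehat A$. Those which are also fixed by the $T_{\ell/N}$, $\ell\in W\cap\Z^{2n}$, form a subspace preserved by $\widehat A^m$. This subspace is not zero: it is defined by the condition that $c_\alpha=0$ unless $N$ divides $\alpha_1,\dots,\alpha_r$. We choose in it an eigenvector $\chi_N$ of $\widehat A^m$, with eigenvalue $\mu_N$, such that $\sup|\B\chi_N|=1$.

We have
$$|\B\chi_N(q,p)|=\Big|\sum_\alpha\overline{c_\alpha}\,g(\alpha/N-q)\,e^{2\pi i\,p\cdot\alpha}\Big|.$$
Taking $q=\alpha/N$ and extracting a Fourier coefficient in $p$, we get $|c_\alpha|\,g(0)\leq1$. It follows that
$$|\B\chi_N(q,p)|\leq\sum_{\alpha_1\in N\Z}e^{-\pi N|\alpha/N-q|^2}\leq CN^ne^{-\pi N\operatorname{dist}(q_1,\Z)^2}.$$
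The microsupport of $(\chi_N)$ is therefore contained in $H:=\{q_1\in\Z\}$.

For each $m$-th root $\theta$ of $\mu_N$, set
$$\psi_{N,\theta}:=\frac1m\sum_{j=0}^{m-1}\theta^{-j}\widehat A^j\chi_N.$$
We have $\widehat A\psi_{N,\theta}=\theta\psi_{N,\theta}$ and $\sum_\theta\psi_{N,\theta}=\chi_N$. One of these vectors, which we call $\psi_N$, satisfies $\sup|\B\psi_N|\geq1/m$. By \eqref{cov} and Lemma \ref{kernel}, $\log|\mu_N|$ is bounded. Hence $(\psi_N)$ is normalized, and its microsupport lies in $H\cup AH\cup\dots\cup A^{m-1}H\neq\T$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ be anisotropic, and consider a normalized sequence of eigenfunctions. They are eigenfunctions of the power of $A$ chosen in Section \ref{sec3}. By Proposition \ref{propagation}, their potential for the complex structure of Section \ref{adapted} is admissible. By Proposition \ref{rigidity}, the microsupport is $\T$. Since the microsupport does not depend on the complex structure, Proposition \ref{reduction} yields (2) and (3). If $A$ is not anisotropic, then both assertions fail by Propositions \ref{converse} and \ref{reduction}.
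\end{proof}

\begin{proof}[Proof of Corollary \ref{order}]
Suppose that eigenfunctions $\psi_k$ of levels $N_k\to\infty$ vanish to order at least $cN_k$ at points $x_k$, with $c>0$. We can assume that $x_k\to x$. By Lelong's inequality, the mass of $N_k^{-1}[D_{\psi_k}]$ in the ball of center $x_k$ and small radius $r$ is at least $c'r^{2n-2}$, with $c'>0$ independent of $k$ and $r$. By Theorem \ref{main}, the limit superior of this mass is $O(r^{2n})$. This is absurd for small $r$.
\end{proof}

\subsection{Examples}\label{examples}
Let $A=M_1\oplus\dots\oplus M_n$, where the $M_i\in\mathrm{SL}_2(\Z)$ are hyperbolic with distinct spectral radii. For every $m\geq1$, the characteristic polynomials of the $M_i^m$ are irreducible and distinct. A rational subspace preserved by $A^m$ is then a sum of coordinate planes, so it is symplectic. Thus $A$ is anisotropic.

Now let $A=M\oplus M$ with $M$ hyperbolic. The algebra $K:=\Q[M]$ is a real quadratic field, it is generated by every positive power of $M$, and its norm is the determinant. The nonzero proper rational subspaces preserved by a power of $A$ are the $K$-lines. These are the symplectic plane $0\oplus\R^2$ and the graphs $\{(v,\beta v)\}$ with $\beta\in K$. On such a graph, $\omega$ is $1+\det\beta$ times the area form in $v$. Hence $A$ is anisotropic if and only if $-1$ is not a norm from $K$. This is the case for $K=\Q(\sqrt3)$, and it is not the case for $K=\Q(\sqrt5)$.

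\subsection{Further results}
The proof does not require exact eigenfunctions.

\begin{thm}
Let $A$ be anisotropic, and let $(\psi_k)$ be a normalized sequence of states. Suppose that there exist $c>0$ and complex numbers $\mu_k$ of modulus one such that
$$\sup|\B(\widehat A\psi_k-\mu_k\psi_k)|\leq e^{-cN_k}.$$
Then $N_k^{-1}[D_{\psi_k}]$ converges to $\omega$.
\end{thm}

\begin{proof}
The proof of Lemma \ref{kernel} applies to every tempered distribution $\chi$ for which $\B\chi$ is bounded. Together with \eqref{cov}, it shows that for each fixed $t\in\Z$ and each compatible complex structure,
$$\sup|\B(\widehat A^t\psi_k-\mu_k^t\psi_k)|=O(e^{-cN_k}).$$
Let $u$ be the potential of any subsequence for the structure $J$ of Section \ref{adapted}, and set $\widetilde u:=\max(u,-c/\pi)$. In the proof of Proposition \ref{propagation}, we now have $u^{J'}\leq\widetilde u\circ A^t$. It follows that $\widetilde u$ satisfies \eqref{star} at the points where $\widetilde u=u$. At the other points, it satisfies \eqref{star} with $y=z$ and $w=A^tz$. Thus $\widetilde u$ is admissible, and Proposition \ref{rigidity} gives $u=0$. We conclude as in Proposition \ref{reduction}.
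\end{proof}

\end{document}
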